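# Non-linearizable automorphisms force flatness in conformal, CR and parabolic geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a real-analytic pseudo-Riemannian manifold that is not conformally flat, every conformal vector field is analytically linearizable at each zero. This answers the normal-form question of Frances and Melnick for analytic metrics of every signature. The analogous result holds for individual automorphisms of Levi-nondegenerate hypersurfaces. In the smooth category, a parabolic geometry with simple model algebra that has a nontrivial automorphism tangent to the identity at a point is flat on an open set having that point in its closure. The same holds for every higher-order fixed point in CR geometry. This settles the flatness question of Čap and Melnick for all irreducible parabolic geometries and for CR structures.

## 1. Introduction

Let $\mathfrak g=\mathfrak g_{-k}\oplus\dots\oplus\mathfrak g_k$ be a graded real **simple** Lie algebra, with parabolic subalgebra $\mathfrak p=\mathfrak g_0\oplus\mathfrak p_+$ and parabolic group $P=G_0\ltimes P_+$. A local automorphism of a Cartan geometry of type $(\mathfrak g,P)$ that fixes a point $x$ has an *isotropy* $h\in P$, defined up to conjugacy. If $1\ne h\in P_+$, then $x$ is a *higher-order fixed point*. The same terms apply to infinitesimal automorphisms, with $h\in\mathfrak p$.

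Geometries with $k=1$ are called *irreducible*. They include conformal, projective, almost Grassmannian, almost quaternionic, almost Lagrangian and almost spinorial structures. *CR type* means that $\mathfrak g=\mathfrak{su}(p+1,q+1)$ with $p+q\ge1$, and that $\mathfrak p$ is the stabilizer of a null line.

### The problems and the best previous results

**Normal forms.** Frances and Melnick [FM13, Question 1.1] asked whether every conformal vector field in dimension at least 3 is conjugate, near a zero, to the Möbius field defined by its isotropy. This holds in Riemannian signature [F12]. For analytic metrics they proved that the field is linearizable or the metric is conformally flat, provided that either

- the signature is Lorentzian [FM13, Theorem 1.2], or
- the linear part of the field is semisimple [FM13, Theorem 1.3].

The Lorentzian theorem is the starting point of the recent local Ferrand–Obata theorem [DFMPZ]. The general case in higher signature remained open.

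For a nonspherical analytic Levi-nondegenerate hypersurface, the stability group is linearizable when the Levi form is definite [KL] or Lorentzian [Ez86]. In general the whole group need not be linearizable [Ez88].

**Higher-order fixed points.** Čap and Melnick [ČM, §1.2] asked which types of higher-order fixed point force flatness on an open set having the fixed point in its closure.

- Such flatness was known for projective [NO] and conformal [FM13] structures, for parabolic contact structures when the 1-jet is trivial, and for certain CR isotropies [ČM].
- For normal irreducible geometries, Melnick and Neusser [MN] proved that the curvature vanishes at the point. They obtained an open flat set for the two extreme types of isotropy.
- Kruglikov and The [KT] proved that symmetries are determined by their 1-jets at non-flat points. They proved this at all points for several classes of non-flat geometries, including the torsion-free ones.
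- Erickson [Er] obtained global results for isolated higher-order fixed points, including the non-null CR ones.

These results leave open, for example, rank-two isotropy in an almost Grassmannian structure of type $(3,3)$, and null isotropy in almost CR geometry.

### New results

All geometries are $C^\infty$ unless stated otherwise. Neither regularity nor normality is assumed.

**Theorem A.** *Let $f$ be a local or infinitesimal automorphism fixing $x$, with isotropy $h$. Assume one of the following:*

*(a) the geometry is irreducible;*

*(b) it is of CR type;*

*(c) $\mathfrak p$ is a maximal subalgebra, and the image of $h$ in $G_0$ (respectively $\mathfrak g_0$) is semisimple.*

*Then either $h$ is conjugate into $G_0$ (respectively $\mathfrak g_0$), so that $f$ is linear in a normal chart at $x$, or the Cartan curvature vanishes to infinite order at $x$.*

Case (c) includes all higher-order fixed points when $\mathfrak p$ is maximal.

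**Theorem B.** *Let $f$ be a nontrivial germ of a local or infinitesimal automorphism fixing $x$. Assume either that $f$ has trivial 1-jet at $x$, or that the geometry is of CR type and $x$ is a higher-order fixed point. Then the geometry is flat on an open set whose closure contains $x$.*

The first case allows any $(\mathfrak g,P)$ with $\mathfrak g$ simple. For irreducible and CR geometries, the answer to the question of Čap and Melnick is therefore "every type".

**Corollary C.** *Let $(M,g)$ be a connected real-analytic pseudo-Riemannian manifold of dimension at least 3, of any signature. If it is not conformally flat, every local conformal transformation or conformal vector field is analytically linearizable at each fixed point. Whether or not it is conformally flat, each is locally analytically conjugate to its isotropy acting on the Einstein universe.*

**Corollary D.** *Let $M\subset\mathbb C^{n+1}$ be a connected real-analytic Levi-nondegenerate hypersurface, of any signature, that is not locally equivalent to a quadric. Every germ of a biholomorphism preserving $M$ and fixing $x\in M$ is holomorphically linearizable at $x$.*

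By [Ez88], the linearizing coordinates must in general depend on the automorphism.

**Corollary E.** *On a connected, non-flat, real-analytic parabolic geometry with $\mathfrak g$ simple, germs of automorphisms and of infinitesimal automorphisms are determined by their 1-jets at any point. If $\mathfrak p$ is maximal, there are no higher-order fixed points.*

The last statement answers [ČM, Question 1], on partially integrable almost CR structures, in the analytic category.

Section 7 shows that infinite-order vanishing in Theorem A cannot be improved to flatness on an open set. I do not settle the $C^\infty$ version of the conjugacy question of [FM13].

### Method

Our method shares a sliding principle with Frances and Melnick's paper on the topology of automorphism groups [FM19]. They replace automorphisms by their holonomy in $P$. They then *slide* the base point along segments $e^{sY}P$ of the model, in order to reduce to a subvariety of rank one.

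Here we show that the nilpotent part of a non-linearizable isotropy moves a complex rank-one subvariety through the fixed point, and we slide along it at the level of jets. The contraction $\kappa(Y,\cdot)$ of the curvature is then a highest weight vector of weight $-2$ for $\mathfrak{sl}_2$. This forces all its derivatives to vanish.

Several ingredients are borrowed. The use of $\mathfrak{sl}_2$-triples at higher-order fixed points comes from [ČM, MN, KT]. Algebraicity of isotropy goes back to Gromov and is used in [FM13]. The weight $-2$ argument was suggested by the fact that rational curves kill the curvature of holomorphic Cartan geometries [BM].

## 2. Preliminaries

We refer to [ČS] for the standard facts in this section.

Put $G=\operatorname{Aut}(\mathfrak g)$ and write $e^A$ for $\exp(\operatorname{ad}A)$. The group $P$ is an open subgroup of the stabilizer of $\mathfrak p$ in $G$. Let $\mathfrak g_-=\bigoplus_{i<0}\mathfrak g_i$, let $B$ be the Killing form, and let $E$ be the grading element.

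The group $P$ preserves the affine space $E+\mathfrak p_+$. The subgroup $P_+$ acts simply transitively on it, and $G_0$ is the stabilizer of $E$.

A *triple* $(X,H,Y)$ satisfies $[H,X]=2X$, $[H,Y]=-2Y$ and $[X,Y]=H$. By the graded Jacobson–Morozov theorem, any nonzero element of $\mathfrak g_{\pm i}$, $i>0$, belongs to a *graded triple*, that is, a triple in $\mathfrak g_i\times\mathfrak g_0\times\mathfrak g_{-i}$.

**Lemma 1.**

1. *Any nonzero $Y\in\mathfrak g_{-k}$, together with $\mathfrak p$, generates $\mathfrak g$.*
2. *For irreducible and CR types, $\mathfrak p$ is a maximal subalgebra.*
3. *If $h\in P$ acts trivially on $\mathfrak g/\mathfrak p$, then $h\in\exp\mathfrak g_k$.*

*Proof.* (1) Since $[\mathfrak g_-,Y]=0$, simplicity and the Poincaré–Birkhoff–Witt theorem give $\mathfrak g=U(\mathfrak g)Y=U(\mathfrak p)Y$.

(2) A subalgebra strictly containing $\mathfrak p$ is graded, because it contains $E$. If it meets $\mathfrak g_{-k}$ nontrivially, apply (1). In CR type, if it meets $\mathfrak g_{-1}$ nontrivially, it contains this irreducible $\mathfrak g_0$-module, and hence also $\mathfrak g_{-2}$.

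(3) Write $h=h_0e^X$ with $h_0\in G_0$ and $X\in\mathfrak p_+$. Then $h_0$ is trivial on $\mathfrak g_-$, hence on its dual $\mathfrak p_+$. These generate $\mathfrak g$, so $h_0=1$.

Now $[X,\mathfrak g]\subset\mathfrak p$, and invariance of $B$ gives $[X,\mathfrak p_+]=0$. A nonzero component $X_j$ of $X$ therefore generates an ideal contained in $\bigoplus_{i\le j}\mathfrak g_i$. Thus $j=k$. ∎

Let $(\pi:\widehat M\to M,\omega)$ be a Cartan geometry of type $(\mathfrak g,P)$. Its curvature is an equivariant function $\kappa:\widehat M\to\Lambda^2\mathfrak g^*\otimes\mathfrak g$ with $\kappa(\mathfrak p,\cdot)=0$. The vector fields $\tilde A=\omega^{-1}(A)$ satisfy

$$[\tilde A,\tilde C]=\omega^{-1}\big([A,C]-\kappa(A,C)\big).\tag{1}$$

Let $\exp(b,A)$ be the image of $b$ under the time-one flow of $\tilde A$. The *normal chart* at $b$ is $\chi_b(A)=\pi\exp(b,A)$, for small $A\in\mathfrak g_-$. A local automorphism $f$ has a $P$-equivariant lift $\hat f$ preserving $\omega$, and

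$$\hat f\exp(b,A)=\exp(\hat fb,A),\qquad \exp(bh,A)=\exp(b,hA)\,h.\tag{2}$$

If $f$ fixes $\pi(b)$, its isotropy at $b$ is defined by $\hat f(b)=bh$. An infinitesimal automorphism has isotropy $h\in\mathfrak p$ when its flow has isotropy $e^{th}$.

If $h\in G_0$, then (2) gives $f\circ\chi_b=\chi_b\circ h$. So $f$ is linear in this chart, and likewise for flows.

We use the sliding principle of [FM10, Proposition 4.3], on which [FM19] is built. Suppose that $he^{tA}=e^{\sigma(t)A}p(t)$ in $G$, where $\sigma(0)=0$ and $p(t)\in P$ is smooth. Then

$$\hat f\exp(b,tA)=\exp(b,\sigma(t)A)\,p(t)\tag{3}$$

on any interval containing $0$ on which both sides are defined. Indeed, both curves start at $bh$, and $\omega$ takes the value $A$ on both velocity vectors.

## 3. Sliding at the level of jets

For $b\in\widehat M$, define
$$\mathfrak s_b=\{A\in\mathfrak g:\ \kappa(A,\cdot)\text{ vanishes to infinite order at }b\}.$$

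**Lemma 2.** *$\mathfrak s_b$ is a subalgebra containing $\mathfrak p$.*

*Proof.* Germs of vector fields vanishing to infinite order at $b$ form a Lie ideal. Write $\equiv$ for congruence modulo this ideal. By (1), $A\in\mathfrak s_b$ exactly when $[\tilde A,\tilde C]\equiv\omega^{-1}[A,C]$ for all $C$. For $A,A'\in\mathfrak s_b$, the Jacobi identity gives
$$[\omega^{-1}[A,A'],\tilde C]\equiv[\tilde A,[\tilde A',\tilde C]]-[\tilde A',[\tilde A,\tilde C]]\equiv\omega^{-1}[[A,A'],C].$$
So $[A,A']\in\mathfrak s_b$. ∎

Let $\mathcal L$ be the complex span of the components of $\kappa$ and of all their iterated derivatives along the fields $\tilde A$. Call $N\in\mathfrak p$ a *formal isotropy at $b$* if $(\tilde Nu)(b)=0$ for all $u\in\mathcal L$.

**Lemma 3.** *Let $h$ be the isotropy at $b$ of a local automorphism, with Jordan decomposition $h=h_se^N$. Then $N$ is a formal isotropy at $b$. If $N$ commutes with some element of $E+\mathfrak p_+$, then $h$ is $P_+$-conjugate into $G_0$.*

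*The analogous statements hold for an infinitesimal automorphism, with $h=h_s+N$.*

*Proof.* The functions
$$D^r\kappa:(A_1,\dots,A_r)\mapsto\tilde A_1\cdots\tilde A_r\kappa$$
are $P$-equivariant and $\hat f$-invariant. So $h$ fixes every tensor $D^r\kappa(b)$.

The subgroup of $G$ that fixes these tensors and preserves $E+\mathfrak p_+$ is algebraic. It therefore contains $h_s$ and all $e^{tN}$. Hence $N$ normalizes $\mathfrak p_+$, so $N\in\mathfrak p$. Moreover $D^r\kappa(be^{tN})$ is constant in $t$. This proves the first claim.

Under the additional hypothesis, $(E+\mathfrak p_+)\cap\ker\operatorname{ad}N$ is a nonempty $h_s$-invariant affine subspace of $\mathfrak g$. Its direction has an $h_s$-invariant complement, because $h_s$ is semisimple. The complement meets the affine subspace in exactly one point. This point is fixed by $h_s$, hence by $h$, and it is $P_+$-conjugate to $E$.

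For infinitesimal automorphisms, apply the same argument to the group $e^{th}$. ∎

For the rest of this section, extend everything complex-linearly to $\mathfrak g_{\mathbb C}$. On $\mathcal M=\mathcal L\otimes\operatorname{End}(\mathfrak g_{\mathbb C})$, define
$$\nabla_A=\tilde A+\rho(A),\qquad \rho(A)T=[\operatorname{ad}A,T],$$
and put $c_A=\kappa(A,\cdot)\in\mathcal M$. For $Z\in\mathfrak p_{\mathbb C}$ and $A\in\mathfrak g_{\mathbb C}$,

$$[\nabla_Z,\nabla_A]=\nabla_{[Z,A]},\qquad \nabla_Zc_A=c_{[Z,A]},\qquad c_Z=0.\tag{4}$$

The first identity follows from (1). The second is the equivariance relation
$$\tilde Z\kappa(A,C)=-[Z,\kappa(A,C)]+\kappa([Z,A],C)+\kappa(A,[Z,C]).$$

Let $\mathcal D$ be the unital algebra generated by the operators $\nabla_A$. By induction on the order of differentiation, $u\in\mathcal M$ vanishes to infinite order at $b$ if $(Du)(b)=0$ for all $D\in\mathcal D$.

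**Lemma 4.** *Let $N$ be a nilpotent formal isotropy at $b$, and let $D\in\mathcal D$. There is $m_0$ such that $(D\nabla_N^mu)(b)=0$ for all $m\ge m_0$ and all $u\in\mathcal M$.*

*Proof.* For every $u\in\mathcal M$ we have $(\nabla_Nu)(b)=\rho(N)u(b)$. Choose $a$ with $\rho(N)^a=0$. Then $(\nabla_N^au)(b)=0$ for all $u$.

The derivation $\delta=[\nabla_N,\cdot]$ of $\mathcal D$ sends $\nabla_A$ to $\nabla_{[N,A]}$. It is therefore locally nilpotent, and $\delta^jD=0$ for all $j$ greater than some $j_0$. Now
$$D\nabla_N^m=\sum_{j=0}^{j_0}(-1)^j\binom mj\nabla_N^{m-j}\,(\delta^jD),$$
so $m_0=a+j_0$ works. ∎

Say that a triple $(X,H,Y)$ in $\mathfrak g_{\mathbb C}$ is *adapted to $N$* if
$$X,H\in\mathfrak p_{\mathbb C},\qquad Y\notin\mathfrak p_{\mathbb C},\qquad(\operatorname{ad}Y)^j(N-X)\in\mathfrak p_{\mathbb C}\quad\text{for all }j\ge0.$$
Geometrically, the triple defines a rational curve through the base point of the complex model, and the vector fields $N$ and $X$ agree along it.

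**Proposition 5.** *Let $N$ be a nilpotent formal isotropy at $b$.*

1. *If $(X,H,Y)$ is adapted to $N$, then $Y\in(\mathfrak s_b)_{\mathbb C}$.*
2. *If $0\neq N\in\mathfrak p_+$, then $\mathfrak s_b\ne\mathfrak p$.*

*Proof.* (1) Put $c=c_Y$. By (4), $\nabla_Xc=c_H=0$ and $\nabla_Hc=-2c$. Also by (4), the operators $\nabla_X,\nabla_H,\nabla_Y$ satisfy the relations of $\mathfrak{sl}_2$. Hence

$$\nabla_X\nabla_Y^mc=-m(m+1)\nabla_Y^{m-1}c.\tag{5}$$

Let $\mathfrak a$ be the largest $\operatorname{ad}Y$-invariant subspace of $\mathfrak p_{\mathbb C}$. For $R\in\mathfrak a$ we have
$$\nabla_Rc=c_{[R,Y]}=0,\qquad \nabla_R\nabla_Y=\nabla_Y\nabla_R+\nabla_{[R,Y]}.$$
By induction on $m$, $\nabla_R\nabla_Y^mc=0$ for all $R\in\mathfrak a$. Since $N-X\in\mathfrak a$, equation (5) holds with $N$ in place of $X$. Iterating gives

$$\nabla_N^m\nabla_Y^mc=\lambda_mc,\qquad\lambda_m=(-1)^m\,m!\,(m+1)!\ne0.\tag{6}$$

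Thus $c\in\nabla_N^m\mathcal M$ for every $m$. By Lemma 4, $(Dc)(b)=0$ for every $D\in\mathcal D$. Taking real and imaginary parts gives $Y\in(\mathfrak s_b)_{\mathbb C}$.

(2) Let $X\in\mathfrak g_i$ be the lowest nonzero component of $N$. Complete it to a graded triple $(X,H,Y)$, and put $c=c_Y$.

Let $\mathcal N$ be the span of the elements $\nabla_{A_1}\cdots\nabla_{A_r}c_{A_0}$, with $r\ge0$ and all $A_j\in\mathfrak g_-$ homogeneous. Each is an eigenvector of $\nabla_E$ with a negative integer eigenvalue. By (4) and induction on $r$, the space $\mathcal N$ is stable under $\nabla_Z$ for $Z\in\mathfrak p$.

Expand $N$ into homogeneous components and use (5). This gives
$$\nabla_N^m\nabla_Y^mc=\lambda_mc+w_m,$$
where $c$ has eigenvalue $-i$ and $w_m\in\mathcal N$ is a sum of eigenvectors with larger eigenvalues. Those eigenvalues lie in $\{-i+1,\dots,-1\}$.

The operator $\Pi=\prod_{j=1}^{i-1}(\nabla_E+j)$ does not depend on $m$. It kills $w_m$ and multiplies $c$ by a nonzero constant. Applying Lemma 4 to $D\Pi$ gives $(Dc)(b)=0$ for every $D$. So $Y\in\mathfrak s_b\setminus\mathfrak p$. ∎

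## 4. Adapted triples and the proof of Theorem A

**Proposition 6.** *Assume irreducible or CR type. If $N\in\mathfrak p$ is nilpotent and commutes with no element of $E+\mathfrak p_+$, then $N$ has an adapted triple.*

*Proof in the irreducible case.* Write $N=N_0+N_1$. For $Z\in\mathfrak g_1$ we have $[N,E+Z]=[N_0,Z]-N_1$. So the hypothesis says that $N_1\notin[N_0,\mathfrak g_1]$. This persists under complexification, and we now work over $\mathbb C$.

Let
$$K=\{A\in\mathfrak g_{-1}:[N_0,A]=0\}.$$
This is the annihilator of $[N_0,\mathfrak g_1]$ under $B$, so the linear form $\ell=B(N_1,\cdot)$ is nonzero on $K$. Among the $Y\in K$ with $\ell(Y)\neq0$, choose one minimizing
$$r(Y)=\operatorname{rank}(\operatorname{ad}Y)+\operatorname{rank}\big((\operatorname{ad}Y)^2\big).$$
Complete it to a graded triple $(X,H,Y)$, and let $\mathfrak g(j)$ be the $j$-eigenspace of $\operatorname{ad}H$. Since $(\operatorname{ad}Y)^3=0$, only $|j|\le2$ occurs, and
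$$J:=\mathfrak g(-2)=(\operatorname{ad}Y)^2\mathfrak g_1\subset\mathfrak g_{-1}.$$

We use the standard relative invariant of $J$. Fix bases of the $\mathfrak g(j)$, and for $A\in J$ put
$$\Delta_j(A)=\det\big((\operatorname{ad}A)^j:\mathfrak g(j)\to\mathfrak g(-j)\big),\qquad\Delta=\Delta_1\Delta_2^2.$$
The powers of $\operatorname{ad}Y$ have maximal rank between weight spaces. Therefore $\Delta(Y)\ne0$, and

$$A\in J,\ \Delta(A)=0\quad\Longrightarrow\quad r(A)<r(Y).\tag{7}$$

For $W\in\mathfrak g(0)$, the logarithmic derivative of $t\mapsto\Delta(e^{tW}Y)$ is
$$-\sum_{j=-2}^2j\,\operatorname{tr}\big(\operatorname{ad}W|_{\mathfrak g(j)}\big)=-B(H,W)=B(X,[W,Y]).$$
Since $J=[\mathfrak g(0),Y]$, it follows that

$$d\Delta_Y=\Delta(Y)\,B(X,\cdot)\quad\text{on }J.\tag{8}$$

Let $A\in J\cap K$ with $\ell(A)=0$. For every $t\in\mathbb C$, the element $Y+tA$ lies in $J\cap K$ and satisfies $\ell(Y+tA)\ne0$. By minimality and (7), the polynomial $t\mapsto\Delta(Y+tA)$ has no root. It is therefore constant, and (8) gives $B(X,A)=0$.

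So $B(X,\cdot)$ is a multiple of $\ell$ on $J\cap K$. The multiple is nonzero because $B(X,Y)\neq0$. After rescaling $X$ and $Y$ inversely, we may assume that $B(X,\cdot)=\ell$ on $J\cap K$.

Taking annihilators in $\mathfrak g_1$, we get $N_1-X\in J^\perp+K^\perp$. That is,
$$N_1=X+R+[N_0,Z],\qquad R,Z\in\mathfrak g_1,\qquad(\operatorname{ad}Y)^2R=0.$$
Then $e^ZN-X=N_0+R$. This element is sent by $\operatorname{ad}Y$ to $[Y,R]\in\mathfrak g_0$, and by $(\operatorname{ad}Y)^2$ to zero. So $(X,H,Y)$ is adapted to $e^ZN$. Since $e^{-Z}$ preserves $\mathfrak p_{\mathbb C}$, it carries this triple to one adapted to $N$. ∎

*Proof in CR type.* Write $\mathfrak g=\mathfrak{su}(V)$, with $\mathfrak p$ the stabilizer of a null line $\mathbb Ce_0$. Then $\mathfrak g_{\mathbb C}=\mathfrak{sl}(V)$, and $\mathfrak p_{\mathbb C}$ is the stabilizer of the flag $\mathbb Ce_0\subset e_0^\perp$. Nilpotency gives $Ne_0=0$.

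Suppose that $e_0\notin\operatorname{im}N=(\ker N)^\perp$. Then some $e\in\ker N$ is not orthogonal to $e_0$. After adding a multiple of $e_0$, we may take $e$ null. The operator acting by $1,-1,0$ on $e_0$, $e$, $\{e_0,e\}^\perp$ lies in $E+\mathfrak p_+$ and commutes with $N$. This is excluded by hypothesis.

Hence $e_0=Ne_1$ for some $e_1$. Put $S=\operatorname{span}(e_0,e_1)$. If $\langle e_0,e_1\rangle\ne0$, let $S'=S^\perp$. Otherwise let $S'$ be any complement of $S$. Take the standard triple on $S$, with $Xe_1=e_0$ and $Ye_0=e_1$, and extend it by zero on $S'$. Clearly $Y\notin\mathfrak p_{\mathbb C}$.

In the first case, $e_0^\perp=\mathbb Ce_0\oplus S'$, so $X,H\in\mathfrak p_{\mathbb C}$. The operator $N-X$ kills $S$ and preserves $S'$, so it commutes with $Y$.

In the second case, $X,H,Y$ have image in $S\subset e_0^\perp$, so again $X,H\in\mathfrak p_{\mathbb C}$. The traceless operators that kill $S$ and preserve $e_0^\perp$ form an $\operatorname{ad}Y$-invariant subspace of $\mathfrak p_{\mathbb C}$, and this subspace contains $N-X$.

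In both cases the triple is adapted to $N$. ∎

**Proof of Theorem A.** Let $b\in\pi^{-1}(x)$, and suppose that the isotropy $h$ at $b$ is not conjugate into $G_0$ (respectively $\mathfrak g_0$). By Lemma 3, its nilpotent part $N$ is a formal isotropy that commutes with no element of $E+\mathfrak p_+$. In particular $N\ne0$.

In cases (a) and (b), Propositions 6 and 5(1) give $\mathfrak s_b\ne\mathfrak p$. In case (c), Jordan decomposition commutes with projection to the Levi factor, so $N\in\mathfrak p_+$. Proposition 5(2) then gives $\mathfrak s_b\ne\mathfrak p$.

In every case $\mathfrak p$ is maximal. By Lemma 2, $\mathfrak s_b=\mathfrak g$, which says that $\kappa$ vanishes to infinite order at $b$. ∎

## 5. Open flat sets

**Proposition 7.** *Let $f$ be a local automorphism with isotropy $e^X$ at $b$, where $(X,H,Y)$ is a graded triple and $0\ne X\in\mathfrak g_i$. Assume that*

- *$\operatorname{ad}H$ has no positive eigenvalue on $\mathfrak g_-$;*
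- *either $i=k$ or $\mathfrak p$ is maximal.*

*Then, for all small $s>0$, the geometry is flat near $\pi\exp(b,sY)$.*

*Proof.* **Step 1.** We show that $\kappa$ vanishes to infinite order at $b'=\exp(b,A)$, for all small $A\in\mathfrak g_-$ with $[H,A]=0$.

By the first assumption, the 2-eigenspace of $\operatorname{ad}H$ lies in $\mathfrak p$. Hence $X_t=e^{-tA}X\in\mathfrak p$. Since $e^Xe^{tA}=e^{tA}e^{X_t}$, formula (3) shows that $f$ has isotropy $e^{X_1}$ at $b'$.

Put $Y'=e^{-A}Y\in\mathfrak g_-\setminus\{0\}$. The triple $(X_1,H,Y')$ is adapted to $X_1$. By Lemma 3 and Proposition 5(1), $Y'\in\mathfrak s_{b'}$.

If $\mathfrak p$ is maximal, this gives $\mathfrak s_{b'}=\mathfrak g$. If $i=k$, then $Y'=Y\in\mathfrak g_{-k}$, and Lemma 1(1) gives the same conclusion.

**Step 2.** We compute the iterates of $f$, as in [ČM]. Put $\gamma(s)=\exp(b,sY)$, and give $\mathfrak g_-$ a Euclidean norm for which the eigenspaces of $\operatorname{ad}H$ are orthogonal.

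Choose a ball $\mathcal U\subset\mathfrak g_-$ about $0$ on which Step 1 applies. Shrinking it, choose $\varepsilon>0$ so that $\exp(\gamma(\sigma),A)$ is defined and lies over the domain of $f$ for all $0\le\sigma\le\varepsilon$ and $A\in\mathcal U$.

Fix $0<s<\varepsilon$, and set
$$s_n=\frac{s}{1+ns},\qquad\tau_n=\frac n{1+ns},\qquad a_n=e^{\log(1+ns)H}.$$
Multiplication of $2\times2$ matrices gives $e^{nX}e^{sY}=e^{s_nY}a_ne^{\tau_nX}$. By (3), the points $b_n=\gamma(s)e^{-\tau_nX}$ therefore satisfy
$$\hat f^n(b_n)=\gamma(s_n)\,a_n.$$
They converge to $b_\infty=\gamma(s)e^{-X/s}$.

The charts $\chi_{b_n}$ form a relatively compact family with common centre $\pi\gamma(s)$. A sufficiently small coordinate ball $W$ about this point is thus represented in each chart by a convex set $W_n\subset\mathcal U$. The sets $W_n$ contain a common neighbourhood $\mathcal V$ of $0$.

If $f^n$ is defined on $W$, then (2) gives

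$$\hat f^n\exp(b_n,A)=\exp(\gamma(s_n),a_nA)\,a_n\qquad(A\in W_n).\tag{9}$$

Since $a_n\mathcal U\subset\mathcal U$, this shows that $f^n(W)$ lies in the domain of $f$. By induction, (9) holds for all $n$.

**Step 3.** Let $A\in\mathcal V$, and let $A^0$ be its component in the zero eigenspace of $\operatorname{ad}H$. By (9),
$$\kappa(\exp(b_n,A))=a_n^{-1}\cdot\kappa\big(\exp(\gamma(s_n),a_nA)\big).$$
We have $s_n=O(1/n)$ and $a_nA=A^0+O(1/n)$. So the point on the right is within $O(1/n)$ of $\exp(b,A^0)$. By Step 1, the curvature there is $O(n^{-r})$ for every $r$.

The action of $a_n^{-1}$ on $\Lambda^2\mathfrak g^*\otimes\mathfrak g$ grows only polynomially in $n$. Letting $n\to\infty$ gives $\kappa(\exp(b_\infty,A))=0$ for all $A\in\mathcal V$. ∎

**Proof of Theorem B.** For an infinitesimal automorphism, pass to its flow at a small nonzero time. By (2), a nontrivial germ has isotropy $h\ne1$.

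Suppose first that the 1-jet is trivial. By Lemma 1(3), $h=e^X$ with $0\ne X\in\mathfrak g_k$. Complete $X$ to a graded triple. Since $Y\in\mathfrak g_{-k}$, we have $[Y,\mathfrak g_-]=0$. So $\mathfrak g_-$ is spanned by lowest weight vectors, whose weights are nonpositive. Proposition 7 applies.

Now suppose that the geometry is of CR type and that $h=e^{Z_1+Z_2}$ with $Z_j\in\mathfrak g_j$. If $Z_1\ne0$, then $[\mathfrak g_1,Z_1]=\mathfrak g_2$, and a change of $b$ removes $Z_2$. So we may assume that $h=e^X$ with $X$ homogeneous. Complete $X$ to a graded triple.

On the standard representation $V$ we have
$$e_0\in XV,\qquad X^2V\subset\mathbb Ce_0,\qquad X^3=0.$$
Thus $e_0\in X^dV$, where $d$ is the largest integer with $X^d\ne0$. So $e_0$ is an eigenvector of $H$ for its largest eigenvalue, $d$.

The map $\mathfrak g_-\to V$, $A\mapsto Ae_0$, is injective and sends weight $\lambda$ to weight $d+\lambda$. Hence every weight $\lambda$ of $\mathfrak g_-$ is nonpositive, and Proposition 7 applies. ∎

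## 6. Proofs of the corollaries

Conformal structures in dimension at least 3 determine canonical irreducible Cartan geometries. Levi-nondegenerate hypersurfaces determine canonical Cartan geometries of CR type. These geometries are analytic when the structure is. They are flat exactly when the structure is conformally flat, respectively locally a quadric [ČS].

On a connected analytic geometry, curvature that vanishes to infinite order at one point vanishes identically.

**Proof of Corollary C.** If the metric is not conformally flat, Theorem A lets us choose $b$ with $h\in G_0$ (respectively $h\in\mathfrak g_0$). The analytic normal charts of $M$ and of the model then conjugate $f$ and $h$ to the same linear map (respectively linear vector field).

If the metric is conformally flat, a local isomorphism with the model sending $b$ to the identity conjugates $f$ to $h$. ∎

**Proof of Corollary D.** Theorem A gives an analytic chart $\chi:(\mathfrak g_-,0)\to(M,x)$ with $f\circ\chi=\chi\circ h$, where $h$ is linear and preserves the grading.

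The differential of $\chi$ identifies $\mathfrak g_{-1}$ with the complex tangent space of $M$ at $x$. The map $h$ is complex-linear there, because $f$ is holomorphic.

Extend $\chi$ to a holomorphic germ $\mathfrak g_-\otimes\mathbb C\to\mathbb C^{n+1}$. The relation $f\circ\chi=\chi\circ h$ persists. Restrict $\chi$ to the $h$-invariant subspace
$$\mathfrak g_{-1}^{1,0}\oplus(\mathfrak g_{-2}\otimes\mathbb C).$$
Its differential maps the first summand onto the complex tangent space, and the second onto a complementary line. So the restriction is a local biholomorphism that linearizes $f$. ∎

**Proof of Corollary E.** Apply Theorem B to $f_1^{-1}f_2$, or to the difference of two vector fields. The last assertion is Theorem A(c), since a nontrivial element of $P_+$ is not conjugate in $P$ to an element of $G_0$. ∎

## 7. Sharpness for smooth metrics

**Proposition 8.** *For $p,q\ge1$ with $n=p+q\ge3$, there is a smooth metric of signature $(p,q)$ on a ball which is not conformally flat on any nonempty open set, and which has a conformal vector field that is not $C^1$-linearizable at a zero.*

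*Proof.* Let $\mathrm{Ein}$ be the projectivized null cone of $\mathbb R^{1,1}\oplus\mathbb R^{p,q}$. Let $e_\pm$ be a null basis of $\mathbb R^{1,1}$, with coordinates $x_\pm$. Put
$$Z=\operatorname{diag}(1,-1)\oplus N,$$
where $N\in\mathfrak{so}(p,q)$ is nilpotent with a single nontrivial Jordan block, of size 3.

Choose a null vector $v$ in that block with $N^2v\ne0$. The orbit of $[v]$ converges to the zero $o=[N^2v]$ of $Z$, at a distance comparable to $1/t$. Orbits of a linear field that converge to the origin do so exponentially. Hence $Z$ is not $C^1$-linearizable at $o$.

Let $U$ be a closed coordinate ball about $o$ that avoids $[e_\pm]$. Let $g_0$ be a metric in the standard conformal class, and write $L_Zg_0=\mu g_0$. The smooth symmetric tensors $g$ on $U$ with $L_Zg=\mu g$ form a Fréchet space $\mathcal E$.

On the dense open set $\Omega=\{x_+x_-\neq0\}$, the function $\tau=\frac12\log|x_+/x_-|$ gives a splitting $\Omega\cong\mathbb R\times\Sigma$ with $Z=\partial_\tau$. The normalization $|x_+x_-|=1$ gives a $Z$-invariant metric $g_1$ on $\Omega$ in the standard class. For compact $C\subset\Sigma$, the set $(\mathbb R\times C)\cap U$ is compact, because the orbits through $C$ tend uniformly to $[e_\pm]$.

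Fix $y\in\Omega\cap\operatorname{int}U$. Near $y$, take a $\tau$-independent product of a flat metric in dimension $n-2$ and a surface metric whose Gauss curvature and its differential are nonzero at $y$. Its Weyl tensor (Cotton tensor if $n=3$) is nonzero at $y$. Cut this metric off in the $\Sigma$ variables, multiply by the function $g_0/g_1$, and extend by zero. The result lies in $\mathcal E$.

The Weyl or Cotton tensor of $g$ at $y$, multiplied by a power of $\det g_y$, is therefore a continuous polynomial map on $\mathcal E$ that is not identically zero. It is nonzero on an open dense subset of $\mathcal E$.

Apply Baire's theorem over a countable dense set of points $y$. This gives a metric $g\in\mathcal E$, as close to $g_0$ as we like, whose Weyl or Cotton tensor is nonzero on a dense set. The field $Z$ is conformal for $g$. ∎
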